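\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Example}[Theorem]{Example}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Multiplicity rigidity of the conformal Laplacian]
{Local multiplicity rigidity of the conformal Laplacian on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a conformal metric on the sphere $S^n,$ $n\geq 3,$ and let
$L_g$ be its conformal Laplacian. We divide the eigenvalues of $L_g$
into consecutive groups whose sizes are the multiplicities of the
round sphere, and denote by $\gamma_k$ the width of the $k$-th group.

We show that in a smooth neighborhood of the round metric $g_0$ all
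$\gamma_k$ vanish if and only if $g$ has constant curvature. More
precisely, let $g=(1+v)g_0,$ where $v$ has no spherical harmonics of
degrees $0$ and $1.$ For every $\eta>0,$ if $v\neq0$ is small enough
in a suitable $C^\nu$ norm, then
$$
\max\{\gamma_k:\; k\leq \|v\|_\infty^{-\eta}\}\geq
\|v\|_\infty^{2+\eta}.
$$
The exponent $2$ is sharp. The proof is based on an exact trace
formula for the second order splitting of the eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}

A differential operator may be determined by the multiplicities of
its eigenvalues alone. The classical example is Borg's theorem
\cite{Bo}: if all periodic and antiperiodic eigenvalues of a
self-adjoint Hill operator, except the lowest one, are double, then
the potential is constant. In higher dimensions the most degenerate
spectrum is that of the round sphere, and the corresponding question
goes back to Yau \cite{Y} (see also \cite{Z96, Z14}).

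{\em Suppose that the Laplacian of a metric on the sphere has the same
sequence of eigenvalue multiplicities as the Laplacian of the round
metric. Must the metric be round?}

Engman \cite{E} gave a positive answer for surfaces of revolution.
Zelditch \cite{Z96} considered the question in all dimensions. He
showed that such a metric is a Zoll metric, and that each of its
eigenvalue clusters (in the sense of Weinstein \cite{We} and Colin de
Verdi\`ere \cite{CdV}) is a single point. In \cite{Z96, Z97, Z14} he
derived from this integral conditions on the curvature along closed
geodesics, and in \cite{Z14} he singled out the local problem, whether
the multiplicities can be preserved under a deformation of the round
metric. If the eigenvalues themselves are given, then the round metric
is determined for $n\leq 6,$ and locally for all $n,$ by theorems of
Tanno \cite{T73, T80}. These theorems use the values of the heat
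invariants, which are not part of our data.

The difficulty of the local problem is already visible in perturbation
theory. A conformal perturbation which is odd under the antipodal map
splits no eigenvalue in the first order, so the linearized problem has
an infinite dimensional kernel. On $S^2$ every such perturbation is
tangent to a family of Zoll metrics (Guillemin \cite{G76}). For
$n\geq3$ there is a second order obstruction, found by Kiyohara
\cite{Ki}, but non-round conformally flat Zoll metrics still exist
arbitrarily close to the round one \cite[Chapter 4]{Be}. The same
degeneracy occurs for odd potentials on the round sphere; their
clusters were studied by Widom \cite{Wi}, Guillemin \cite{G81} and
Uribe \cite{U}.

In this paper we solve the local problem for the conformal Laplacian
$$
L_g=-\Delta_g+\frac{n-2}{4(n-1)}\,\mathrm{Scal}_g
$$
in the conformal class of the round metric $g_0,$ in every dimension
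$n\geq3.$ We prove (Theorem~\ref{rigid}) that

{\em a conformal metric $g$ close to $g_0$ has constant curvature if
and only if $L_g$ and $L_{g_0}$ have the same multiplicities.}

No symmetry or analyticity of $g$ is assumed. Moreover, we bound from
below the splitting that a given perturbation must produce, and we
show that it occurs among the first few eigenvalue groups
(Theorem~\ref{gap}). It is known that the nonzero eigenvalues of $L_g$
are simple for a generic metric in a conformal class (Canzani
\cite{Ca}), but this does not exclude exceptional metrics. We know of
no earlier rigidity theorem for the multiplicities on $S^n,$
$n\geq3,$ that covers a whole neighborhood of $g_0$ in its conformal
class. Our result is local, and it does not answer the question for
the Laplace--Beltrami operator; see the end of Section 5.

In Section 2 we reduce each group of eigenvalues to a matrix, which is
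linear in the even part of the perturbation and quadratic in its odd
part. The task is to show that these two contributions cannot cancel.
In Section 3 we sum certain weighted traces of the matrices over all
groups. The sums are expressed exactly by the squared moduli of the
Fourier coefficients, along a great circle, of a transform of the odd
part, and the even part changes only the term of index one. So, if no
eigenvalue splits, then the third coefficient has (up to higher order
errors) the same modulus on all great circles. For a topological
reason it vanishes on one of them. Section 4 carries out this argument
with polynomial bounds, and Section 5 contains examples and an
application to Maxwell's fish eye.

\section{Preliminaries}

Throughout, $n\geq3$ and $\alpha=(n-1)/2.$ By $C, c$ we denote positive
constants that depend only on $n.$ Let $\sigma$ be the invariant
probability measure on $S^n\subset\mathbb{R}^{n+1}.$ We write
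$\|\cdot\|$ for the norm of $L^2(\sigma)$ and for the operator norm,
and identify a function with the operator of multiplication by it.

Let $\mathcal{H}_k$ be the space of spherical harmonics of degree $k,$
let $d_k\leq C(k+1)^{n-1}$ be its dimension, and let $P_k$ be the
orthogonal projection onto it. Then
\begin{equation}
\label{ell}
L_{g_0}=\sum_{k\geq0}\ell_kP_k,\qquad
\ell_k=\Big(k+\frac n2\Big)\Big(k+\frac n2-1\Big)
=(k+\alpha)^2-\frac14 .
\end{equation}
We have $\ell_k\asymp(k+1)^2,$ and $|\ell_j-\ell_k|\geq k+1$ for
$j\neq k.$

Let $g=(1+v)g_0,$ where $v>-1$ is a smooth function. By conformal
covariance, the eigenvalues of $L_g$ are those of the problem
\begin{equation}
\label{pencil}
L_{g_0}\,y=\lambda\,(1+v)\,y .
\end{equation}
We list them in nondecreasing order, with multiplicities, and divide
the list into consecutive groups of $d_0,d_1,d_2,\ldots$ terms. Let
$\gamma_k$ be the difference between the largest and the smallest
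term of the $k$-th group.

For real continuous functions $u,w$ we define the following
self-adjoint operators in $\mathcal{H}_k:$
\begin{equation}
\label{QB}
Q_k(u)=\sum_{j\neq k}\frac{P_k\,u\,P_j\,u\,P_k}{\ell_j-\ell_k},\qquad
B_k(w,u)=P_k\,w\,P_k+\ell_kQ_k(u).
\end{equation}
Clearly,
\begin{equation}
\label{Qbound}
\|Q_k(u)-Q_k(\tilde u)\|\leq
\frac{(\|u\|_\infty+\|\tilde u\|_\infty)\,\|u-\tilde u\|_\infty}{k+1}.
\end{equation}
The distance of an operator $X$ in $\mathcal{H}_k$ from the scalar
operators is denoted by
$$
\osc X=\min_{\zeta\in\mathbb{C}}\|X-\zeta I\|.
$$

The next lemma is the usual Lyapunov--Schmidt reduction (compare with
\cite{KM, DM} in the case of Hill operators). We give the proof
because the dependence on $k$ matters.

\begin{Lemma}
\label{red}
There is $c_0=c_0(n)>0$ such that if $\delta=\|v\|_\infty$ and
$(k+1)^n\delta\leq c_0,$ then
\begin{align}
\label{red1}
\osc B_k(v,v)&\leq C(k+1)^n(\gamma_k+\delta^3),\\
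\label{red2}
\gamma_k&\leq C(k+1)^2\osc B_k(v,v)+C(k+1)^4\delta^3 .
\end{align}
\end{Lemma}

\begin{proof}
Let $\lambda_i,$ $1\leq i\leq d_k,$ be the $k$-th group, and let $y_i$
be corresponding solutions of \eqref{pencil}, orthonormal with respect
to $(1+v)\,d\sigma.$ By the min-max principle,
$\ell_k/(1+\delta)\leq\lambda_i\leq\ell_k/(1-\delta).$ So, for small
$c_0,$ we have $|\lambda_i-\ell_k|\leq2\delta\ell_k\leq(k+1)/2.$ Set
$R(\lambda)=\sum_{j\neq k}(\ell_j-\lambda)^{-1}P_j.$ Then
$$
\|\lambda_iR(\lambda_i)\|\leq C(k+1),\qquad
\|\lambda_iR(\lambda_i)-\ell_kR(\ell_k)\|\leq C(k+1)^2\delta .
$$
With $f_i=P_ky_i$ and $\zeta_i=\ell_k/\lambda_i-1,$ equation
\eqref{pencil} splits into
$$
y_i-f_i=\lambda_iR(\lambda_i)\,v\,y_i,\qquad \zeta_if_i=P_k\,v\,y_i .
$$
The first equation gives $\|y_i-f_i\|\leq C(k+1)\delta,$ and then
$$
\|y_i-f_i-\ell_kR(\ell_k)\,v f_i\|\leq C(k+1)^2\delta^2 .
$$
Inserting this in the second one we obtain
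\begin{equation}
\label{red3}
\|B_k(v,v)f_i-\zeta_if_i\|\leq C(k+1)^2\delta^3 .
\end{equation}
For $a\in\mathbb{C}^{d_k}$ with Euclidean norm $|a|,$ we have
$$
\Big\|\sum a_if_i\Big\|\geq
\Big((1+\delta)^{-1/2}-Cd_k^{1/2}(k+1)\delta\Big)|a|\geq\frac{|a|}2 ,
$$
so $(f_i)$ is a basis of $\mathcal{H}_k.$ Moreover,
$\max_{i,j}|\zeta_i-\zeta_j|\asymp\gamma_k/\ell_k.$ Hence
$$
\|B_k(v,v)-\zeta_1I\|\leq Cd_k^{1/2}\big(\gamma_k+(k+1)^2\delta^3\big),
$$
which proves \eqref{red1} because $\alpha+2\leq n.$ Finally,
\eqref{red3} shows that
$|\zeta_i-\zeta|\leq\|B_k(v,v)-\zeta I\|+C(k+1)^2\delta^3$ for every
$\zeta,$ and \eqref{red2} follows.
\end{proof}

By a {\em frame} we mean an orthonormal pair $E=(e,e')$ in
$\mathbb{R}^{n+1}.$ For a frame $E$ and a function $f$ on $S^n$ we set
$$
z=z_E(x)=x\cdot e+i\,x\cdot e'=re^{i\theta},
$$
$$
\widehat f_E(m)=\frac1{2\pi}\int_0^{2\pi}
f(e\cos\vartheta+e'\sin\vartheta)\,e^{-im\vartheta}\,d\vartheta .
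$$

\begin{Lemma}
\label{schur}
Let $f$ be a polynomial.

(a) If $l\geq3$ is odd, then
$\|P_lf\|_\infty\leq Cl^{2n}\sup_E|\widehat f_E(3)|.$

(b) If $k\geq1,$ then
$\|P_{2k}f\|_\infty\leq Ck^{2n}\sup_E\big|\int fz_E^{2k}\,d\sigma\big|.$
\end{Lemma}

\begin{proof}
The spaces $\mathcal{H}_l$ are irreducible and pairwise inequivalent
under $SO(n+1).$ Therefore, for every linear functional $\Lambda$ on
the polynomials on $S^n,$ the Schur orthogonality relations give
$$
\int_{SO(n+1)}|\Lambda(f\circ O)|^2\,dO
=\sum_l\frac1{d_l}\,\|P_lf\|^2\,
\big\|\Lambda|_{\mathcal{H}_l}\big\|^2 .
$$
Since $\|P_lf\|_\infty\leq d_l^{1/2}\|P_lf\|,$ it follows that
$$
|\Lambda Y|\,\|P_lf\|_\infty\leq d_l\sup_O|\Lambda(f\circ O)|
\quad\text{if}\;\;Y\in\mathcal{H}_l,\;\|Y\|\leq1 .
$$
For (a) we take $\Lambda f=\widehat f_E(3)$ and
$Y=C_l^\alpha(x\cdot e)/C_l^\alpha(1),$ where
$$
C_l^\alpha(\cos\vartheta)=\sum_{j=0}^l
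\frac{(\alpha)_j(\alpha)_{l-j}}{j!\,(l-j)!}\,e^{i(l-2j)\vartheta}
$$
is the Gegenbauer polynomial and $(a)_j=a(a+1)\cdots(a+j-1).$ All these
coefficients are at least $1,$ and $C_l^\alpha(1)\leq Cl^{n-2}.$ Thus
$|\Lambda Y|\geq cl^{2-n}.$

For (b) we take $\Lambda f=\int fz^{2k}d\sigma$ and $Y=\bar z^{2k}.$
Then
$\Lambda Y=(2k)!\,\Gamma(\alpha+1)/\Gamma(2k+\alpha+1)\geq ck^{-\alpha}.$
\end{proof}

We shall use several classical formulas (see
\cite[\S\S 5.12, 10.22, 10.23]{DLMF}). By Gegenbauer's expansion, the
operator $F_t$ in $L^2(\sigma)$ with kernel $e^{it\,x\cdot y},$ $t>0,$
is
\begin{equation}
\label{plane}
F_t=\Gamma(\alpha+1)\,(2/t)^\alpha\sum_{k\geq0}i^kJ_{k+\alpha}(t)\,P_k .
\end{equation}
For the Bessel functions we have
\begin{equation}
\label{mellin}
\int_0^\infty J_a(\rho t)\,\frac{dt}{t^{s+1}}
=\frac{\rho^s}{2^{s+1}}\,
\frac{\Gamma(\frac{a-s}2)}{\Gamma(\frac{a+s}2+1)},
\qquad 0<s<a,\;\;\rho\geq0,
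\end{equation}
\begin{equation}
\label{ws1}
\int_0^\infty J_a(t)^2\,\frac{dt}{t^{q}}
=\frac{\Gamma(q)\,\Gamma(a+\frac{1-q}2)}
{2^q\,\Gamma(\frac{1+q}2)^2\,\Gamma(a+\frac{1+q}2)},
\qquad 0<q<2a+1,
\end{equation}
\begin{equation}
\label{ws2}
\int_0^\infty J_a(t)J_b(t)\,\frac{dt}t
=\frac2\pi\,\frac{\sin\frac\pi2(a-b)}{a^2-b^2},
\qquad a,b>0,\;\;a\neq b .
\end{equation}
Further, for $p>-1,$
\begin{equation}
\label{beta}
I(p,\beta):=\frac1{2\pi}\int_0^{2\pi}
\Big(2\sin\frac\phi2\Big)^pe^{-i\beta\phi}\,d\phi
=\frac{e^{-i\pi\beta}\,\Gamma(p+1)}
{\Gamma(1+\frac p2+\beta)\,\Gamma(1+\frac p2-\beta)} .
\end{equation}
Finally, by the Funk--Hecke formula (cf. \cite{Bec}), for $0<a<1$ the
operator with kernel $|x-y|^a$ is a nonzero multiple of
\begin{equation}
\label{riesz}
\sum_{k\geq0}\epsilon_k(a)P_k,\qquad
\epsilon_k(a)=\frac{\Gamma(k-\frac a2)}{\Gamma(k+n+\frac a2)} .
\end{equation}
Notice that $\epsilon_k(2-n)=1/\ell_k.$

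\section{Weighted traces}

Fix a frame $E.$ Let $R_\phi$ be the rotation which multiplies $z_E$ by
$e^{i\phi}$ and fixes the vectors orthogonal to $e,e'.$ Set
$U_\phi f=f\circ R_\phi$ and
$\Pi_\mu=\frac1{2\pi}\int_0^{2\pi}e^{-i\mu\phi}U_\phi\,d\phi.$ For an
integer $\mu\geq0$ and an operator $X$ in $\mathcal{H}_k$ we define the
{\em weighted trace}
\begin{equation}
\label{tau}
\tau_\mu(X)=\tau^E_\mu(X)=\sum_{j=0}^{n-1}(-1)^j\binom{n-1}j
\tr(\Pi_{\mu+j}X).
\end{equation}
From now on we write $\kappa=\mu+\alpha.$ Since
$1-e^{-i\phi}=2ie^{-i\phi/2}\sin\frac\phi2,$ we have
\begin{equation}
\label{tau2}
\tau_\mu(X)=\frac{i^{n-1}}{2\pi}\int_0^{2\pi}
\Big(2\sin\frac\phi2\Big)^{n-1}e^{-i\kappa\phi}\,
\tr(U_\phi X)\,d\phi .
\end{equation}

The individual traces in \eqref{tau} may grow like $k^{n-2}.$ The
finite difference removes this growth for the operators that we need.
Let $\mathcal{A}_k(N)$ be the linear span of the operators
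$P_kf_1P_jf_2P_k,$ where $j\geq0$ and $f_1,f_2$ are polynomials of
degree at most $N.$ It contains the identity, and it contains
$B_k(w,u)$ if $u,w$ are polynomials of degree at most $N.$

\begin{Lemma}
\label{decay}
If $N\geq1$ and $X\in\mathcal{A}_k(N),$ then
$$
|\tau_\mu(X)|\leq C\,\frac{(N+\mu)^{2n}}{k+1}\,\|X\| .
$$
\end{Lemma}

\begin{proof}
We first show that $t(\mu)=\tr(\Pi_\mu X),$ $\mu=0,1,\ldots,k,$ is a
polynomial in $\mu$ of degree at most $D=4N+n-2.$

Let $\mathcal{P}_k$ be the space of homogeneous polynomials of degree
$k$ on $\mathbb{R}^{n+1},$ and let $H_k$ be its projection onto the
harmonic ones along $|x|^2\mathcal{P}_{k-2}.$ For $f\in\mathcal{P}_k$
we have, on $S^n,$
\begin{equation}
\label{ladder}
x_a\,H_kf=H_{k+1}(x_af)+\frac1{2(k+\alpha)}\,
H_{k-1}\Big(\partial_af-\frac{x_a\,\Delta f}{2(k+\alpha-1)}\Big),
\end{equation}
where $\Delta$ is the Euclidean Laplacian and the last term is omitted
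if $k=0.$ Indeed, if $f$ is harmonic, then so is
$x_af-|x|^2\partial_af/(2k+2\alpha).$ If $f=|x|^2f_1,$ then
$\partial_af\equiv2x_af_1$ and $\Delta f\equiv4(k+\alpha-1)f_1$ modulo
$|x|^2,$ so both sides vanish.

Repeated use of \eqref{ladder} shows that $XH_k=H_k\mathcal{D},$ where
$\mathcal{D}$ is a degree preserving differential operator of order at
most $4N$ with polynomial coefficients. We use the coordinates
$z,\bar z$ and $\xi\in\mathbb{R}^{n-1},$ so that
$|x|^2=z\bar z+|\xi|^2.$ The polynomials $H_k(z^\mu\xi^\omega),$
$|\omega|=k-\mu,$ form a basis of $\Pi_\mu\mathcal{H}_k.$ The operator
$\mathcal{D}$ is a linear combination of terms
$$
z^a\,\bar z^b\,\xi^\beta\,
\partial_z^{a'}\partial_{\bar z}^{b'}\partial_\xi^{\beta'} .
$$
Such a term contributes to $t(\mu)$ only if $b'=0$ and $a=a'+b.$ In
that case it maps $z^\mu\xi^\omega,$ modulo $|x|^2,$ to
$$
a'!\,\beta'!\,\binom\mu{a'}\binom\omega{\beta'}\,
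z^\mu\,(-|\xi|^2)^b\,\xi^{\omega+\beta-\beta'} .
$$
The coefficient of $z^\mu\xi^\omega$ here is
$\binom\mu{a'}\binom\omega{\beta'}$ times a number independent of $\mu$
and $\omega.$ Since
$$
\sum_{|\omega|=k-\mu}\binom\omega{\beta'}
=\binom{k-\mu+n-2}{|\beta'|+n-2},\qquad 0\leq\mu\leq k,
$$
and $a'+|\beta'|\leq4N,$ our claim follows.

We have $\dim\Pi_\mu\mathcal{H}_k\leq(k+1)^{n-2},$ so
$|\tr(\Pi_\mu X)|\leq(k+1)^{n-2}\|X\|$ for all $\mu\geq0.$ This proves
the lemma if $k<2D^2+\mu+n.$ Otherwise we apply Markov's inequality
$$
\max_{[0,k]}|t'|\leq\frac{2D^2}k\,\max_{[0,k]}|t| .
$$
Every point of $[0,k]$ lies within $1/2$ of an integer, so it gives
$\max_{[0,k]}|t|\leq2(k+1)^{n-2}\|X\|.$ Applying it $n-1$ times we get
$$
|\tau_\mu(X)|\leq\max_{[0,k]}|t^{(n-1)}|
\leq2\Big(\frac{2D^2}k\Big)^{n-1}(k+1)^{n-2}\|X\| ,
$$
which completes the proof.
\end{proof}

For a real odd polynomial $u$ we set
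\begin{equation}
\label{psi}
\psi=\sum_{l\;\mathrm{odd}}(-1)^{(l-1)/2}\,
\frac{\Gamma(\frac l2+\alpha)}{\Gamma(\frac l2+1)}\,P_lu .
\end{equation}
Up to a constant factor, $\psi$ is the restriction to $S^n$ of the
Fourier transform of $|x|^{-2}u(x/|x|).$ The ratios of the Gamma
functions in \eqref{psi} lie between $1$ and $Cl^\alpha.$

We call an odd integer $m\geq1$ {\em exceptional} if $m/2-\alpha$ is a
nonnegative integer, i.e., if $n$ is even and $m\geq n-1.$ In
particular, $m=1$ is never exceptional. If $m$ is not exceptional, we
set
\begin{equation}
\label{h1}
h_m(\mu)=\frac1{\kappa^2-m^2/4},\qquad
c_m=\frac{(-1)^{(m-1)/2}\,\pi m}
{4\,\Gamma(\alpha+\frac m2)\,\Gamma(\alpha-\frac m2)} .
\end{equation}
If $m$ is exceptional and $j=m/2-\alpha,$ we set
\begin{equation}
\label{h2}
h_m(\mu)=\begin{cases}1,&\mu=j,\\0,&\mu\neq j,\end{cases}\qquad
c_m=\frac{(-1)^{j+(m-1)/2}\,\pi\,j!}{4\,(j+n-2)!} .
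\end{equation}
In all cases $0<|c_m|\leq C.$ For even $n$ this is clear, and for odd
$n$ it follows from the identity
$|\Gamma(\alpha+\frac m2)\Gamma(\alpha-\frac m2)|
=\pi\prod_{|j|<\alpha}|\frac m2+j|.$

\begin{Proposition}
\label{quad}
If $u$ is a real odd polynomial of degree at most $N,$ then for every
frame $E$ and every integer $\mu\geq0$
\begin{equation}
\label{trace}
\sum_{k\geq0}\tau_\mu(Q_k(u))=
\sum_{m\;\mathrm{odd},\;1\leq m\leq N}
c_m\,|\widehat\psi_E(m)|^2\,h_m(\mu).
\end{equation}
\end{Proposition}

The computation below amounts to the double Gegenbauer expansion of
$|a-b|^s\,\mathrm{sgn}(a-b),$ studied by Kobayashi and Leontiev
\cite{KL}, continued analytically to $s=1-n.$ We derive what we need
from \eqref{plane}--\eqref{beta}.

\begin{proof}
Set $X_{kj}=P_kuP_juP_k.$ It vanishes unless $k-j$ is odd and
$|k-j|\leq N,$ and we sum only over such pairs. Consider
\begin{equation}
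\label{t1}
\tr(U_\phi F_t\,u\,F_t^*\,u)=
\iint e^{it(R_\phi x-x)\cdot y}\,u(x)u(y)\,d\sigma(x)\,d\sigma(y).
\end{equation}
By \eqref{plane}, the left-hand side equals
\begin{equation}
\label{t2}
\Gamma(\alpha+1)^2\,(2/t)^{n-1}\sum_{k,j}i^{k-j}
J_{k+\alpha}(t)J_{j+\alpha}(t)\,\tr(U_\phi X_{kj}).
\end{equation}
If $z(x)=re^{i\theta}$ and $z(y)=r'e^{i\theta'},$ then
$$
(R_\phi x-x)\cdot y=-2rr'\sin\tfrac\phi2\,
\sin\big(\theta-\theta'+\tfrac\phi2\big).
$$
We use the expansion
$e^{-i\rho\sin\beta}=\sum_{m\in\mathbb{Z}}J_{-m}(\rho)e^{im\beta}.$
Since $u$ is an odd polynomial, only odd $m$ with $|m|\leq N$
contribute, and for them $J_{-m}=-J_m.$ Thus the right-hand side of
\eqref{t1} equals
\begin{equation}
\label{t3}
-\sum_m\sum_\pm\pm\,e^{\pm im\phi/2}\iint
J_m\big(2trr'\sin\tfrac\phi2\big)\,e^{\pm im(\theta-\theta')}\,
u(x)u(y)\,d\sigma\,d\sigma .
\end{equation}
Here and below $m$ runs over the odd integers in $[1,N].$

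Let $0<s<1$ and $p=s+n-1.$ We integrate \eqref{t2} and \eqref{t3} in
$\phi$ as in \eqref{tau2}, and then over $t>0$ against $t^{-s-1}dt.$
By \eqref{mellin} and \eqref{beta}, the result is
\begin{multline}
\label{t4}
\Gamma(\alpha+1)^2\sum_{k,j}i^{k-j}\,W_{kj}(s)\,\tau_\mu(X_{kj})\\
=-\frac{i^{n-1}}{2^{p+1}}\sum_m
\frac{\Gamma(\frac{m-s}2)}{\Gamma(\frac{m+s}2+1)}\,|a_m(s)|^2\,
\Big[I\big(p,\kappa-\tfrac m2\big)-I\big(p,\kappa+\tfrac m2\big)\Big],
\end{multline}
where
$$
W_{kj}(s)=\int_0^\infty J_{k+\alpha}(t)J_{j+\alpha}(t)\,
\frac{dt}{t^{s+n}},\qquad
a_m(s)=\int u\,r^se^{-im\theta}\,d\sigma .
$$
On the right, Fubini's theorem applies because
$|J_m(\rho)|\leq\min(1,\rho).$ On the left we have $k+j\geq1,$ so the
integrals $W_{kj}(s)$ converge absolutely in the strip
$-n<\mathrm{Re}\,s<1.$ By \eqref{ws1} and the Cauchy--Schwarz
inequality, the integrals of the absolute values are
$O(k^{-n-\mathrm{Re}\,s})$ as $k\to\infty,$ locally uniformly in the
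strip. By Lemma~\ref{decay}, $\tau_\mu(X_{kj})=O(1/k).$ This justifies
the termwise integration and shows that the left-hand side of
\eqref{t4} is holomorphic in the whole strip.

Next we compute $a_m(s).$ Restricting $F_tu$ to the great circle of $E$
and taking the $m$-th Fourier coefficient, we get from \eqref{plane}
$$
i^m\int u\,J_m(tr)\,e^{-im\theta}\,d\sigma
=\Gamma(\alpha+1)(2/t)^\alpha\sum_li^lJ_{l+\alpha}(t)\,
\widehat{(P_lu)}_E(m).
$$
Integration against $t^{-s-1}dt$ gives, by \eqref{mellin},
$$
\frac{\Gamma(\frac{m-s}2)}{\Gamma(\frac{m+s}2+1)}\,a_m(s)
=i^{1-m}\,\Gamma(\alpha+1)\,\widehat{\psi^s}_E(m),
$$
where
$$
\psi^s=\sum_{l\;\mathrm{odd}}i^{l-1}\,
\frac{\Gamma(\frac{l-s}2)}{\Gamma(\frac{l+s}2+\alpha+1)}\,P_lu .
$$
The function $\psi^s$ is real for real $s,$ and $\psi^{1-n}=\psi.$ Now
\eqref{t4} takes the form
\begin{multline}
\label{t5}
\sum_{k,j}i^{k-j}\,W_{kj}(s)\,\tau_\mu(X_{kj})
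=-\frac{i^{n-1}}{2^{p+1}}\sum_m
\frac{\widehat{\psi^s}_E(m)\,\widehat{\psi^s}_E(-m)}
{\Gamma(\frac{m-s}2)}\\
\times\Gamma\big(\tfrac{m+s}2+1\big)
\Big[I\big(p,\kappa-\tfrac m2\big)-I\big(p,\kappa+\tfrac m2\big)\Big].
\end{multline}
The right-hand side is meromorphic in $s,$ so \eqref{t5} holds in the
strip. We let $s\to1-n,$ i.e., $p\to0.$

Since $i^{k-j}\sin\frac\pi2(k-j)=i$ for odd $k-j,$ formulas
\eqref{ws2} and \eqref{ell} show that the left-hand side tends to
$-\frac{2i}\pi\sum_k\tau_\mu(Q_k(u)).$

On the right we set $b=\alpha-m/2.$ Then
$\frac{m+s}2+1=1+\frac p2-b,$ $\;\kappa-\frac m2=b+\mu$ and
$\kappa+\frac m2=b+\mu+m.$ For an integer $j\geq0,$ the ratio
$\Gamma(1+\frac p2-b)/\Gamma(1+\frac p2-b-j)$ is a polynomial in $p$
whose value at $p=0$ is $(-1)^j(b)_j.$ Therefore, by \eqref{beta},
$$
\lim_{p\to0}\Gamma\big(1+\tfrac p2-b\big)\,I(p,b+j)
=e^{-i\pi b}\,G_j,\qquad G_j=\frac{(b)_j}{\Gamma(b+j+1)} .
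$$
Since $i^{n-1}e^{-i\pi b}=i^m,$ we obtain
$$
\sum_k\tau_\mu(Q_k(u))=\frac\pi4\sum_m(-1)^{(m-1)/2}\,
\frac{|\widehat\psi_E(m)|^2}{\Gamma(\alpha+\frac m2)}\,
(G_\mu-G_{\mu+m}).
$$
If $m$ is not exceptional, then $G_j=1/((b+j)\Gamma(b)),$ which leads
to \eqref{h1}. If $m$ is exceptional, then $G_j=0$ for $j\neq-b,$ while
$G_j=(-1)^jj!$ for $j=-b.$ As $-b<m,$ this leads to \eqref{h2}.
\end{proof}

The linear term of $B_k$ produces only the first of the functions
$h_m.$

\begin{Lemma}
\label{lin}
If $w$ is a polynomial of degree at most $N,$ $N\geq1,$ then there is a
number $b(E)$ such that $|b(E)|\leq CN^{2n}\|w\|_\infty$ and
$$
\sum_{k\geq0}\frac{\tau_\mu(P_kwP_k)}{\ell_k}=b(E)\,h_1(\mu),
\qquad\mu\geq0 .
$$
\end{Lemma}

\begin{proof}
Since $\epsilon_k(a)=O(k^{-n-\mathrm{Re}\,a}),$ Lemma~\ref{decay} shows
that the sum
$$
S_\mu(a)=\sum_k\epsilon_k(a)\,\tau_\mu(P_kwP_k)
$$
is meromorphic for $\mathrm{Re}\,a>-n$ and has no pole at $a=2-n.$ For
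$0<a<1$ the kernels of the series \eqref{riesz} converge uniformly.
Hence $\sum_k\epsilon_k(a)\tr(U_\phi P_kwP_k)$ is a multiple,
independent of $\phi,$ of
$$
\int|R_\phi x-x|^a\,w(x)\,d\sigma
=\Big(2\sin\frac\phi2\Big)^a\int r^aw\,d\sigma .
$$
By \eqref{tau2}, $S_\mu(a)$ equals $I(p,\kappa),$ $p=a+n-1,$ times a
number independent of $\mu.$ In view of \eqref{beta},
$$
\big(\kappa+1+\tfrac p2\big)\,S_{\mu+1}(a)
=\big(\kappa-\tfrac p2\big)\,S_\mu(a).
$$
By analytic continuation this holds at $a=2-n,$ where $p=1$ and
$\epsilon_k=1/\ell_k.$ It says that $(\kappa^2-\frac14)S_\mu(2-n)$ does
not depend on $\mu.$ The bound for this number follows from
Lemma~\ref{decay} with $\mu=0.$
\end{proof}

It remains to extract the coefficient of $h_3.$

\begin{Lemma}
\label{inv}
Let $N\geq3,$ and let $T_\mu=\sum_mb_mh_m(\mu),$ where $m$ runs over
the odd integers in $[1,N]$ and $b_m\in\mathbb{C}.$ Then, for every
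integer $M\geq N+n,$
$$
|b_3|\leq N^C\Big(\max_{0\leq\mu\leq M}|T_\mu|
+\frac1M\max_m|b_m|\Big).
$$
\end{Lemma}

\begin{proof}
Let $n$ be even, and put $b_m=0$ for $m>N.$ If $\mu\geq N,$ then
$h_m(\mu)=0$ for all exceptional $m\leq N.$ So, for such $\mu,$
$$
T_\mu\prod_{m\;\mathrm{odd},\;1\leq m\leq n-3}(\kappa^2-m^2/4)
$$
is a polynomial in $\kappa^2$ of degree less than $(n-2)/2.$ We
interpolate it at the $(n-2)/2$ nodes given by $\mu=N,N+1,\ldots,$ and
evaluate it at $\kappa^2=m^2/4.$ Lagrange's formula gives
$|b_m|\leq N^C\max_{\mu\leq M}|T_\mu|$ for $m\leq n-3.$ This proves
the lemma if $n\geq6.$ If $n=4,$ we use in addition that
$T_0=b_1/2+b_3.$

Let $n$ be odd, so $\alpha$ is an integer. Consider the even rational
functions
$$
T(\zeta)=\sum_m\frac{b_m}{\zeta^2-m^2/4},\qquad
q(\zeta)=\prod_{j=0}^{\alpha-1}
\frac{\zeta^2-j^2}{\zeta^2-(N+j+\frac12)^2} .
$$
The poles of $Tq$ are simple and lie at half-integers, where
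$\cot\pi\zeta$ vanishes. Therefore the odd function
$$
T(\zeta)\,q(\zeta)\,\frac{\pi\cot\pi\zeta}{\zeta^2-9/4}
$$
can have poles only at $\pm3/2$ and at the integers $\kappa$ with
$|\kappa|\geq\alpha,$ and they are simple. It is $O(|\zeta|^{-4})$ on
large circles of half-integer radius, so its residues sum to zero:
$$
\frac{\pi^2}9\,q(3/2)\,b_3=\sum_{\mu\geq0}
\frac{q(\kappa)\,T_\mu}{\kappa^2-9/4} .
$$
Here $|q(3/2)|\geq cN^{-2\alpha}$ and $|q(\kappa)|\leq CN^\alpha.$ For
$\mu>M$ we use the bound $|T_\mu|\leq CN\max|b_m|,$ and the lemma
follows.
\end{proof}

\section{Main results}

First we show that the linear and the quadratic terms in \eqref{QB}
cannot compensate each other.

\begin{Theorem}
\label{poly}
There is an integer $A=A(n)$ with the following property. Let
$N\geq3,$ and let $u$ and $w$ be real polynomials of degree at most $N$
such that $u$ is odd, $w$ is even and $P_1u=P_0w=0.$ Then
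\begin{equation}
\label{main}
\|u\|_\infty^2+\|w\|_\infty\leq
N^A\max_{k\leq N^A}\,\osc B_k(w,u).
\end{equation}
\end{Theorem}

\begin{proof}
Let $K\geq M\geq N+n$ be integers to be chosen later. Set
$$
B_k=B_k(w,u),\qquad\Theta=\max_{k\leq K}\osc B_k,\qquad
\Xi=\|u\|_\infty^2+\|w\|_\infty .
$$
By Proposition~\ref{quad} and Lemma~\ref{lin}, for every frame $E$ we
have
$$
T_\mu(E):=\sum_{k\geq0}\frac{\tau^E_\mu(B_k)}{\ell_k}
=\sum_mb_m(E)\,h_m(\mu),
$$
where
\begin{equation}
\label{b3}
b_3(E)=c_3\,|\widehat\psi_E(3)|^2,\qquad
\max_m|b_m(E)|\leq N^C\,\Xi .
\end{equation}

The weighted trace of a scalar operator does not depend on the frame.
Therefore, by Lemma~\ref{decay}, any two frames $E,E'$ satisfy
$$
|\tau_\mu^E(B_k)-\tau_\mu^{E'}(B_k)|\leq
C\,\frac{(N+\mu)^{2n}}{k+1}\,\osc B_k .
$$
For $k>K$ we use the bound $\osc B_k\leq C(k+1)\Xi,$ which follows from
\eqref{Qbound}. Summing over $k$ we get
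$$
|T_\mu(E)-T_\mu(E')|\leq CM^{2n}\Big(\Theta+\frac\Xi K\Big),
\qquad 0\leq\mu\leq M .
$$
Now Lemma~\ref{inv}, applied to the differences $b_m(E)-b_m(E'),$ gives
\begin{equation}
\label{diff}
|b_3(E)-b_3(E')|\leq N^C\,\Omega,\qquad
\Omega:=M^{2n}\Big(\Theta+\frac\Xi K\Big)+\frac\Xi M .
\end{equation}

There is a frame $E'$ with $\widehat\psi_{E'}(3)=0.$ Indeed, if a frame
is turned in its own plane through the angle $\vartheta,$ then
$\widehat\psi_E(3)$ is multiplied by $e^{3i\vartheta}.$ If this
continuous function of $E$ had no zeros, it would have winding number
$3$ along a closed curve of frames. This is impossible, because the
manifold of frames is an $S^{n-1}$-bundle over $S^n,$ and so it is
simply connected for $n\geq3.$

With this $E',$ \eqref{b3} and \eqref{diff} imply
$\sup_E|\widehat\psi_E(3)|^2\leq N^C\Omega.$ By Lemma~\ref{schur}(a),
\eqref{psi} and the condition $P_1u=0,$
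\begin{equation}
\label{uest}
\|u\|_\infty^2\leq N^C\,\Omega .
\end{equation}

Next we estimate $w.$ For $1\leq k\leq N/2$ and any frame, $z^k$ and
$\bar z^k$ are orthogonal elements of $\mathcal{H}_k$ of norm at most
$1.$ Hence
$$
\Big|\int w\,z^{2k}\,d\sigma\Big|
=\big|\langle(B_k-\ell_kQ_k(u))\,z^k,\bar z^k\rangle\big|
\leq\Theta+CN\|u\|_\infty^2 .
$$
Since $P_0w=0,$ Lemma~\ref{schur}(b) and \eqref{uest} yield
$\|w\|_\infty\leq N^C\Omega.$

Thus $\Xi\leq N^a\Omega$ with an integer $a=a(n)\geq n.$ We choose
$M=N^{a+1}$ and $K=N^{a+1}M^{2n}.$ Since $N\geq3,$ we get
$\Xi\leq N^aM^{2n}\Theta+\frac23\Xi,$ so $\Xi\leq K\Theta.$ This is
\eqref{main} with $A=(a+1)(2n+1).$
\end{proof}

The loss in \eqref{main} is only polynomial in $N,$ so it can be
absorbed by the smoothness of the metric.

\begin{Theorem}
\label{gap}
For every $n\geq3$ and $\eta>0$ there are $\nu\in\mathbb{N}$ and
$\delta_0>0$ with the following property. If $v$ is a smooth real
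function on $S^n$ such that
$$
P_0v=P_1v=0,\qquad\|v\|_{C^\nu}\leq1,\qquad
0<\delta:=\|v\|_\infty\leq\delta_0,
$$
then for the metric $(1+v)g_0$ we have
\begin{equation}
\label{gapest}
\max_{k\leq\delta^{-\eta}}\gamma_k\geq\delta^{2+\eta}.
\end{equation}
\end{Theorem}

\begin{proof}
We may assume that $\eta<1.$ Set
$$
\varepsilon=\frac\eta{2A(n+1)},\qquad
N=\lfloor\delta^{-\varepsilon}\rfloor,\qquad K=N^A ,
$$
so that $K^{n+1}\leq\delta^{-\eta/2}.$ Fix an even
$\nu>\alpha+1+4/\varepsilon.$ All the estimates below hold if
$\delta_0$ is small enough.

Let $u$ and $w$ be the odd and the even part of $\sum_{l\leq N}P_lv.$
For $l\geq1$ we have
$\|P_lv\|_\infty\leq d_l^{1/2}\|P_lv\|\leq C_\nu\,l^{\alpha-\nu}.$
Therefore
\begin{equation}
\label{trunc}
\|v-u-w\|_\infty\leq\delta^3,\qquad
\|u\|_\infty\leq2\delta,\qquad\|w\|_\infty\leq2\delta .
\end{equation}
Since $u$ is odd, $P_kuP_k=0.$ By \eqref{Qbound} and \eqref{trunc},
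$$
\|B_k(v,v)-B_k(w,u)\|\leq C(k+1)\big(\delta\|w\|_\infty+\delta^3\big).
$$
Lemma~\ref{red} applies to all $k\leq K.$ So, with
$\gamma=\max_{k\leq K}\gamma_k,$ Theorem~\ref{poly} and \eqref{red1}
give
$$
\|u\|_\infty^2+\|w\|_\infty\leq
C\delta^{-\eta/2}\big(\gamma+\delta^3+\delta\|w\|_\infty\big).
$$
The last term is absorbed by the left-hand side. On the other hand,
\eqref{trunc} implies that
$\delta^2\leq C(\|u\|_\infty^2+\|w\|_\infty).$ Hence
$\delta^{2+\eta/2}\leq C(\gamma+\delta^3),$ and \eqref{gapest} follows.
\end{proof}

\begin{Theorem}
\label{rigid}
For every $n\geq3$ there are $\nu\in\mathbb{N}$ and $\varepsilon_0>0$
such that for a smooth metric $g=(1+v)g_0$ on $S^n$ with
$\|v\|_{C^\nu}\leq\varepsilon_0$ the following conditions are
equivalent.

(a) The distinct eigenvalues of $L_g,$ in increasing order, have
multiplicities $d_0,d_1,d_2,\ldots.$

(b) The metric $g$ is a constant multiple of $\Phi^*g_0$ for some
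M\"obius transformation $\Phi$ of $S^n.$
\end{Theorem}

\begin{proof}
It is clear that (b) implies (a). To prove the converse, take $\nu$ and
$\delta_0$ from Theorem~\ref{gap} with $\eta=1/2.$

For $a\in\mathbb{R}^{n+1},$ let $\Phi_a$ be the time one map of the
gradient of the function $a\cdot x$ on $S^n.$ It is a M\"obius
transformation, and $\Phi_a^*g_0=\rho_ag_0$ with
$\rho_a=1-2a\cdot x+O(|a|^2).$ For small $b\in\mathbb{R}$ we have
$$
(1+b)\,\Phi_a^*g=(1+\tilde v)g_0,\qquad
\tilde v=(1+b)\,\rho_a\,(1+v\circ\Phi_a)-1 .
$$
The map $(a,b,v)\mapsto(P_0+P_1)\tilde v$ is continuously
differentiable on $\mathbb{R}^{n+2}\times C^2(S^n).$ Its derivative in
$(a,b)$ at the origin is the isomorphism $(a,b)\mapsto b-2a\cdot x.$ By
the implicit function theorem, there are $a,b$ with
$|a|+|b|\leq C\|v\|_{C^2}$ such that $P_0\tilde v=P_1\tilde v=0.$ Then
$\|\tilde v\|_{C^\nu}\leq C_\nu\varepsilon_0\leq\min(1,\delta_0)$ if
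$\varepsilon_0$ is small.

Condition (a) is preserved by isometries and by scaling, so all
$\gamma_k$ vanish for the metric $(1+\tilde v)g_0.$ By
Theorem~\ref{gap}, $\tilde v=0,$ which proves (b).
\end{proof}

\section{Examples}

1. The exponent $2$ in Theorem~\ref{gap} cannot be lowered.

\begin{Example}
Let $v$ be odd, $\delta=\|v\|_\infty$ and $0<\eta<1/n.$ If $\delta$ is
small enough, then
$$
\max_{k\leq\delta^{-\eta}}\gamma_k\leq C\,\delta^{2-3\eta}.
$$
\end{Example}

Indeed, in this case $B_k(v,v)=\ell_kQ_k(v).$ By \eqref{Qbound} and
\eqref{red2}, $\gamma_k\leq C(k+1)^3\delta^2$ as long as
$(k+1)^n\delta\leq c_0.$

\bigskip

2. The term with $m=1$ in \eqref{trace} can really be cancelled by the
linear term, so the condition $P_1u=0$ in Theorem~\ref{poly} is
necessary.

\begin{Example}
Let $u=x_1$ and $w=(3x_1^2-1)/4.$ Then $B_k(w,u)=0$ for all $k.$
\end{Example}

Indeed, the metric $(\cosh a-x_1\sinh a)^{-2}g_0$ is isometric to
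$g_0,$ and its conformal factor is $1+2au+4a^2w+O(a^3).$ It remains to
apply \eqref{red3} with $\zeta_i=0,$ divide by $a^2$ and let $a\to0.$
Replacing $w$ by $w-P_0w$ changes $B_k$ only by a scalar.

\bigskip

3. Stereographic projection transforms \eqref{pencil} into the
Helmholtz equation
\begin{equation}
\label{helm}
-\Delta y=\lambda\,\mathfrak{n}(\xi)^2\,y,\qquad
y\in\dot H^1(\mathbb{R}^n),\qquad
\mathfrak{n}(\xi)=\frac{2\sqrt{1+v}}{1+|\xi|^2} .
\end{equation}
For $v=0$ the refractive index $\mathfrak{n}$ is Maxwell's fish eye.
There are many other media in which all rays are closed, and in the WKB
approximation their eigenfrequencies come in degenerate groups (see Tyc
\cite{Ty}). Theorem~\ref{rigid} shows that near the fish eye this
degeneracy is exact only in the trivial cases.

\begin{Corollary}
Let $n\geq3,$ and let $v$ be smooth with
$\|v\|_{C^\nu(S^n)}\leq\varepsilon_0.$ The eigenvalues of \eqref{helm}
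have the same multiplicities as those of Maxwell's fish eye if and only
if $\mathfrak{n}(\xi)=a/(b^2+|\xi-\xi_0|^2)$ for some $a,b>0$ and
$\xi_0\in\mathbb{R}^n.$
\end{Corollary}

\bigskip

4. Conformal covariance is used in an essential way: in \eqref{pencil}
the perturbation is $\lambda v,$ with $v$ independent of $\lambda.$ For
the Laplace--Beltrami operator in dimension $n\geq3,$ and for
perturbations which are not conformal, the quadratic term contains
derivatives of the perturbation, and our computation does not reduce
its traces to squares as in \eqref{trace}. We have not proved rigidity
in these cases, nor for metrics far from the round one.

\end{document}
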